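# A local uncertainty principle for arithmetic sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Granville and Soundararajan showed that a sequence with arithmetic structure is badly distributed either in long arithmetic progressions or in short ones. We show that it is always badly distributed in short ones. Irregularities of Maier's size occur in every long enough interval, in progressions with $y$ terms and difference at most $y^{1+\epsilon}$. They also occur on average over large moduli, so the Elliott–Halberstam estimate fails at level $x/(\log x)^A$ for every such sequence. No distribution hypothesis is needed, and the results apply unconditionally to twin primes, to prime values of polynomials, and to any set of primes.

## 1. Introduction

This paper combines the strengths of two limitations to equidistribution, one due to Roth and one due to Maier.

Roth [9] proved that a subset of an interval of length $y^2$, with density away from $0$ and $1$, has discrepancy $\gg y^{1/2}$ in some progression of difference at most $y$. His theorem needs no information about the set, holds in every interval, and uses small differences. However, the discrepancy is only that of a random set.

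Maier [8] found intervals of length $(\log x)^A$ in which the number of primes is wrong by a constant factor. Hildebrand and Maier [7] treated longer intervals. Friedlander and Granville [2, 3], and the four authors together [4], treated progressions to large moduli; in particular the Elliott–Halberstam estimate for primes fails at level $x/(\log x)^A$. Balog and Wooley [1] found Maier's phenomenon among sums of two squares. These discrepancies are far larger than random ones, but each proof relies on knowing that the sequence is well distributed in certain long progressions.

Granville and Soundararajan [5] turned this into an uncertainty principle for general arithmetic sequences. Either the sequence is irregular in a long progression, to a modulus which may be as large as $\exp((\log x)^c)$, or it is irregular in short intervals and short progressions. For the twin primes nobody can exclude the first alternative. Their conclusion also concerns a single modulus, so it does not rule out a mean value estimate of Elliott–Halberstam type.

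We show that for short progressions the alternative is unnecessary. Discrepancies of Maier's size occur for every arithmetic sequence, in every long enough interval, and essentially in Roth's range of differences.

### 1a. Examples

• Fix $A$, however large, and $\epsilon>0$, and put $y=[(\log x)^A]$. For every large $x$, the interval $(x,x+\exp((\log x)^\epsilon)]$ contains a progression with $y$ terms and difference at most $y^{1+\epsilon}$ in which the number of twin primes differs from the Hardy–Littlewood prediction by $\gg y/(\log x)^2$.

• Fix $0<\tau<1/2$ and put $y=[\exp((\log x)^\tau)]$. Then $(x,x+\sqrt x]$ contains such a progression with an error of at least $y^{1-\tau-\epsilon}$. Thus square-root cancellation fails for twin primes over the range of lengths obtained for primes in [5]. Both statements extend to prime $k$-tuples and to prime values of fixed polynomials.

• Let $\mathcal A$ be any set of primes in $(x,2x]$, and let $Q=x/(\log x)^A$. Write $\mathcal A(\ell;b)$ for the number of its elements that are $\equiv b \pmod \ell$. Then
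$$
\sum_{Q<\ell\le 2Q}\ \max_{(b,\ell)=1}\Big|\mathcal A(\ell;b)-\frac{|\mathcal A|}{\phi(\ell)}\Big|\gg_A|\mathcal A|.
$$
The same holds with other local factors in the main term, such as those predicted for twin primes.

• The simplest case shows the idea. Let $P$ be the product of the primes up to $z$, and let $\Phi(t)$ count the positive integers up to $t$ that are coprime to $P$. For a set $\mathcal A$ of primes, let $D(\ell,y)$ be the proportion of $P+\ell,\dots,P+y\ell$ lying in $\mathcal A$. If $P+\ell m$ is prime then $(\ell m,P)=1$. Counting the pairs $m\le y_1$, $\ell\le y_2$ with $P+\ell m\in\mathcal A$ in two ways gives
$$
\frac1{\Phi(y_2)}\sum_{\substack{\ell\le y_2\\(\ell,P)=1}}D(\ell,y_1)
=\frac{\Phi(y_1)/y_1}{\Phi(y_2)/y_2}\cdot\frac1{\Phi(y_1)}\sum_{\substack{m\le y_1\\(m,P)=1}}D(m,y_2). \tag{1.1}
$$
For $y_1=[z^u]$ and $y_2=[z^v]$ with $u,v>1$, the middle factor tends to $\omega(u)/\omega(v)$, where $\omega$ is Buchstab's function. This differs from $1$ for suitable arbitrarily large $u$ and $v$. So no set of primes has asymptotically the same positive density on all these progressions.

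### 1b. General results

Fix a squarefree integer $W$, the product of the primes that we wish to ignore. A *model* is a collection of numbers $g(\ell;b)\ge0$, for $(\ell,W)=1$ and $b\pmod\ell$, with $g(1;b)=1$ and the following properties.

**(M1)** If $(\ell,m)=1$ then $g(\ell m;b)=g(\ell;b)g(m;b)$.

**(M2)** If $d\mid\ell$, then the mean of $g(\ell;n)$ over the classes $n\equiv b\pmod d$ is $g(d;b)$.

**(M3)** The function $n\mapsto g(\ell;n)$ is a linear combination of indicator functions of residue classes, and the absolute values of the coefficients have sum $\ll_\epsilon\ell^\epsilon$.

The model predicts that a proportion $g(\ell;b)/\ell$ of the sequence lies in the class $b\pmod \ell$. Put
$$\beta(p)=1-\min_b g(p;b)\in[0,1].$$
We call the model *arithmetic* if
$$
\liminf_{z\to\infty}\sum_{z^{1-\eta}<p\le z}\frac{\beta(p)}p>0\qquad\text{for each }\eta\in(0,1). \tag{1.2}
$$
Some such condition is needed to exclude the sequence of all integers. In §6 we check that the usual predictions are arithmetic models. Implied constants may depend on $g$ and $W$, but never on the sequence.

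Let $\mathcal A=(a(n))$ be a real sequence. If $I$ is a progression with $y$ terms, difference $\ell$ and first term $n$, put $g(I)=g(\ell;n)$ and $\mathcal A(I)=\sum_{m\in I}a(m)$. Given a proposed density $\rho>0$, the error in the prediction is measured by
$$
\Delta(I)=\frac{\mathcal A(I)}{\rho y}-g(I).
$$

**Theorem 1.1.** *Let $g$ be an arithmetic model and let $\epsilon>0$. There is a constant $u_0$ such that the following holds for large $x$. Let $y=(\log x)^u$ be an integer, with $u_0\le u\le\frac12\sqrt{\log x}$. Then, for any real sequence and any $\rho>0$, every interval of length $x$ contains progressions $I$ and $I'$ with*
$$
\Delta(I)-\Delta(I')\ge u^{-(1+\epsilon)u}.
$$
*Each has exactly $y$ terms, their differences are coprime to $W$ and at most $y^{1+\epsilon}$, and they have a term in common.*

For a finitely supported sequence put $|\mathcal A|=\sum_n a(n)$ and $\mathcal A(\ell;b)=\sum_{n\equiv b\ (\ell)}a(n)$, and let
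$$
\mathcal E(\ell)=\max_b\Big|\mathcal A(\ell;b)-\frac{g(\ell;b)}\ell|\mathcal A|\Big|.
$$

**Theorem 1.2.** *Let $g$ be an arithmetic model and let $\epsilon>0$. There is a constant $u_0$ such that the following holds for large $x$. Suppose that $u_0\le u\le\log\log x$ and $Q\ge x/(\log x)^u$. Then every non-negative sequence supported in an interval of length $x$ satisfies*
$$
\sum_{\substack{Q<\ell\le2Q\\(\ell,W)=1}}\mathcal E(\ell)\ge u^{-(1+\epsilon)u}|\mathcal A|.
$$

So at level $x/(\log x)^A$ one cannot save more than a constant. For fixed $B$, one cannot save $(\log x)^B$ at level
$$x\exp\big(-(B-\epsilon)(\log\log x)^2/\log\log\log x\big).$$

For sets of primes we can also count the irregular moduli and specify the sign of the error.

**Theorem 1.3.** *Fix $A>0$ and any model $g$. There is a $\delta>0$ such that the following holds for large $x$, with $Q=x/(\log x)^A$. If $\mathcal A$ is any non-empty set of primes in $(x,2x]$, then at least $\delta Q$ moduli $\ell\in(Q,2Q]$, coprime to $W$, have a class $b$ with*
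$$
\mathcal A(\ell;b)<(1-\delta)\frac{g(\ell;b)}{\ell}|\mathcal A|.
$$

The last result shows that $y^{1+\epsilon}$ in Theorem 1.1 cannot be replaced by $y^{1-\epsilon}$.

**Theorem 1.4.** *For any model $g$ and any $D\ge1$ there is a real sequence such that*
$$\mathcal A(I)=g(I)|I|+O_\epsilon(D^{1+\epsilon})$$
*for every progression $I$ whose difference is coprime to $W$ and at most $D$.*

**Remarks.**

• We do not obtain irregularities in plain intervals. In this generality that is impossible, by [5, Example 6]. For the twin primes we leave it open.

• The sequence in Theorem 1.4 may take negative values. We do not know whether the exponent $1$ is also the threshold for non-negative sequences.

• The case $\rho=1$ of Theorem 1.1 already covers every real sequence, so the obstruction lies in the model itself. Its predictions for different short progressions are inconsistent with one another.

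The entries of Maier's matrix are linear in the row and column numbers. Its columns share one large common difference, and one needs information about the sequence to that modulus. We add a bilinear term, so that the rows and the columns are short progressions of the same kind, with varying differences. The closest earlier idea is that of Friedlander and Granville [2]. They write $p-a=\ell m$, where $a$ has many small prime factors, and evaluate the progressions to the small modulus $m$ by known results on primes. Here neither direction has to be evaluated. Our one substantial input is the oscillation theorem for multiplicative functions from [5].

In §2 we construct the matrix and reduce the problem to oscillations of a multiplicative function. These are supplied in §3. Theorems 1.1 and 1.2 are proved in §4, and Theorem 1.3 in §5. In §6 we verify the examples and prove Theorem 1.4.

## 2. The framework

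**Lemma 2.1.** *If $(\ell,W)=1$ and $d,K\ge1$, then*
$$
\sum_{0\le k<K}g(\ell;n+dk)=K\,g((\ell,d);n)+O_\epsilon(\ell^\epsilon).
$$

*Proof.* By (M3) the sum is $K\mu+O_\epsilon(\ell^\epsilon)$, with $\mu$ independent of $K$. Letting $K\to\infty$ shows that $\mu$ is the mean of $g(\ell;\cdot)$ over the classes congruent to $n$ modulo $(\ell,d)$. Now apply (M2). ∎

Let $q$ be squarefree and coprime to $W$. Choose $b$ with $g(p;b)=1-\beta(p)$ for all $p\mid q$, and put
$$
f(n)=g((n,q);b)=\prod_{p\mid(n,q)}(1-\beta(p)). \tag{2.1}
$$
Write $\bar f(S)$ for the mean of $f$ over a finite set $S$. Given an integer $y\ge2$, a *block* is a progression of $y$ positive integers, coprime to $W$, with difference $W$.

Take blocks $S=\{s_i\}$ and $T=\{t_j\}$, where $s_i=s_0+Wi$ and $t_j=t_0+Wj$ for $0\le i,j<y$. Let $r\ge1$ be coprime to $q$. Choose positive integers $\ell_0,m_0$ coprime to $W$, and an integer $n$, with
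$$
\ell_0\equiv rs_0,\qquad m_0\equiv rt_0,\qquad W(n-b)\equiv rs_0t_0\pmod q. \tag{2.2}
$$
Our matrix has the entries
$$
\boxed{\,n_{ij}=n+im_0+j\ell_0+Wrij\,}\qquad(0\le i,j<y).
$$
Its $i$-th row $R_i$ is a progression with difference $\ell_i=\ell_0+Wri$. Its $j$-th column $C_j$ is a progression with difference $m_j=m_0+Wrj$. All these differences are coprime to $W$, and (2.2) gives
$$
\ell_i\equiv rs_i,\qquad m_j\equiv rt_j,\qquad W(n_{ij}-b)\equiv rs_it_j\pmod q. \tag{2.3}
$$
Hence $(\ell_i,q)=(s_i,q)$, and every entry of $R_i$ is congruent to $b$ modulo this number. The same applies to the columns.

Now let $n$ run through $K$ consecutive members of its class modulo $q$, keeping the other parameters fixed. Lemma 2.1 gives
$$
\sum_n g(R_i)=Kf(s_i)+O(\ell_i^{1/2}),\qquad \sum_n g(C_j)=Kf(t_j)+O(m_j^{1/2}). \tag{2.4}
$$
So the rows predict the relative density $\bar f(S)$ for the matrix, while the columns predict $\bar f(T)$.

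**Proposition 2.2.** *Let $S,T\subset[1,Y]$ be blocks with $\bar f(S)-\bar f(T)\ge\delta>0$, and let $C$ be a sufficiently large constant. For any real sequence and any $\rho>0$, every interval of length $CqY/\delta+Y^2$ contains intersecting $y$-term progressions $I,I'$, with differences in $T$ and $S$ respectively, such that $\Delta(I)-\Delta(I')\ge\delta/2$.*

*Proof.* Take $r=1$, $\ell_0=s_0$ and $m_0=t_0$. Then $\ell_i=s_i$, $m_j=t_j$ and
$$n_{ij}=n+(s_it_j-s_0t_0)/W\in[n,n+Y^2).$$
Since $\sum_i\mathcal A(R_i)=\sum_j\mathcal A(C_j)$, we have
$$
\frac1y\sum_j\Delta(C_j)-\frac1y\sum_i\Delta(R_i)=\frac1y\sum_i g(R_i)-\frac1y\sum_j g(C_j).
$$
The matrix lies in the given interval for a run of $K\ge CY/(2\delta)$ permitted values of $n$. By (2.4), the right side has mean at least $\delta-O(Y^{1/2}/K)\ge\delta/2$ over these values. For one of them, some column and some row therefore satisfy $\Delta(C_j)-\Delta(R_i)\ge\delta/2$. They share the entry $n_{ij}$. ∎

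To reach typical large moduli we choose the parameters at random. Suppose that $Y_1\ge1$ and $0\le Y_0\le Y_1/2$ are integers with $Wy\mid Y_1-Y_0$. Call the set of integers in $(Y_0,Y_1]$ coprime to $W$ a *tiled set*. It is a disjoint union of blocks, and for each $d$ the proportion of its elements divisible by $d$ is $\ll 1/d$.

**Proposition 2.3.** *Let $U,V$ be tiled sets with $\bar f(U)-\bar f(V)\ge\delta>0$, and let $Q\ge4Wqy$. Suppose that $\mathcal A$ is non-negative and supported in an interval $J$ of length $X\le yQ/2$. Then*
$$
\delta|\mathcal A|\ll\frac q{\phi(q)}\sum_{\substack{Q<\ell\le2Q\\(\ell,W)=1}}\mathcal E(\ell)+\theta|\mathcal A|,\qquad\text{where }\ \theta=\frac X{yQ}+\frac q{\sqrt Q}.
$$

*Proof.* Put $M=[Q/(2Wq)]$, and fix partitions of $U$ and $V$ into blocks. Choose, uniformly and independently, a block $S$ of $U$, a block $T$ of $V$, and $r\in[1,q]$ coprime to $q$. Then choose $\ell_0$ and $m_0$ uniformly from the integers in $(Q,Q+MWq]$ that are $\equiv1\pmod W$ and satisfy (2.2). There are $M$ choices for each, and all $\ell_i$ and $m_j$ lie in $(Q,2Q]$.

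Fix these choices. Let $\Sigma$ be the sum of $a(n_{ij})$ over all $i,j$ and over all integers $n$ allowed by (2.2).

Consider the row $R_i$. As $\mathcal A$ is non-negative,
$$0\le\mathcal A(R_i)\le\mathcal A(\ell_i;n_{i0}).$$
Equality holds on the right if the interval $[n_{i0},n_{i0}+y\ell_i)$ contains $J$, and on the left if it misses $J$. The values of $n$ for which it contains $J$ form a run of
$$K=y\ell_i/q+O(X/q+1)$$
consecutive permitted values, and so do those for which it meets $J$. Over either run, (2.4) gives
$$
\sum_n\mathcal A(\ell_i;n_{i0})=\frac{|\mathcal A|}{\ell_i}\big(Kf(s_i)+O(Q^{1/2})\big)+O(K\mathcal E(\ell_i)).
$$
Therefore, summing over all permitted $n$,
$$
\frac qy\sum_n\mathcal A(R_i)=|\mathcal A|f(s_i)+O\big(\theta|\mathcal A|+Q\,\mathcal E(\ell_i)\big).
$$
The mean of the left side over $i$ is $q\Sigma/y^2$. The columns give a second formula for the same quantity. Subtracting the two and taking expectations, we obtain
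$$
\delta|\mathcal A|\ll\theta|\mathcal A|+Q\,\mathbb E\,\mathcal E(\ell_i)+Q\,\mathbb E\,\mathcal E(m_j), \tag{2.5}
$$
where $i$ and $j$ are now also chosen uniformly.

It remains to bound the probability that $\ell_i$ equals a given $\ell$. Put $d=(\ell,q)$. By (2.3) we need $(s_i,q)=d$. This has probability $\ll1/d$, since $s_i$ is uniform on $U$. Given $S$ and $i$, (2.3) then determines $r$ modulo $q/d$, an event of probability $1/\phi(q/d)$. Given also $r$, the value of $\ell_0$ is determined. Hence
$$
\mathbb P(\ell_i=\ell)\ll\frac1{d\,\phi(q/d)M}\le\frac1{\phi(q)M}\ll\frac q{\phi(q)Q}.
$$
The same bound holds for $m_j$, and the Proposition follows from (2.5). ∎

We can now state our general theorems, which use the model at one scale only. Fix $0<\eta\le1/100$ and $c>0$, and let $u_0$ be large in terms of $\eta$, $c$, $g$ and $W$. Suppose that
$$
\sum_{z^{1-\eta}<p\le z}\frac{\beta(p)}p\ge c,\qquad y=z^u\in\mathbb N,\qquad u_0\le u\le\sqrt z, \tag{2.6}
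$$
and put $\delta=u^{-(1+21\eta)u}$. Note that $z\ge u_0^2$ is then large.

**Theorem 2.4.** *Assume (2.6). For any real sequence and any $\rho>0$, every interval of length $e^{2z}$ contains intersecting $y$-term progressions $I,I'$, with differences coprime to $W$ and at most $y^{1+19\eta}$, such that $\Delta(I)-\Delta(I')\ge\delta/2$.*

**Theorem 2.5.** *Assume (2.6), and let $C$ be a sufficiently large constant. If $\mathcal A$ is non-negative and supported in an interval of length $X$, and $Q\ge\max(e^{3z},CX/(\delta y))$, then*
$$
\sum_{\substack{Q<\ell\le2Q\\(\ell,W)=1}}\mathcal E(\ell)\gg\delta|\mathcal A|.
$$

The hypothesis on the primes in (2.6) corresponds to that of [5, Theorems 2.4 and 2.5]. We keep $\eta$ and $W$ fixed, whereas they may vary slowly there.

## 3. Oscillating mean values

Let $z$ be large, and let $k$ be an integer with no prime factor above $z$. Let $F$ be multiplicative, with $0\le F\le1$ and $F(n)=F((n,k))$, and let $\gamma_F$ be its mean value. Put
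$$
E(v)=z^{-v}\sum_{n\le z^v}(F(n)-\gamma_F),
$$
$$
H_j(\xi)=\sum_{p\mid k}\frac{1-F(p)}p\,p^{\xi/\log z}\Big(\frac{\log(z/p)}{\log z}\Big)^j,\qquad J(\xi)=\sum_{p\mid k}p^{2\xi/\log z-2}.
$$
We abbreviate $H_0(\xi)$, $H_2(\xi)$ and $J(\xi)$ to $H$, $H_2$ and $J$. The following is [5, Theorem 3.1].

**Theorem 3.1 (Granville and Soundararajan).** *If $1\le\xi\le\frac23\log z$ and $v\ge0$, then*
$$|E(v)|\le\exp(H-\xi v+5J).$$
*Suppose also that $\xi\ge\pi$ and that $\tau:=\sqrt{(5H_2+19J+5)/H}\le1/2$. Then there are $v_\pm\in[H(1-2\tau),H(1+2\tau)]$ with*
$$
\pm E(v_\pm)\ge\frac1{20\xi H}\exp(H-\xi v_\pm-5H_2-5J).
$$

We need this for tiled sets. The passage to a prescribed length $y$ follows the proof of [5, Corollary 3.5].

**Corollary 3.2.** *Assume (2.6), and let $q$ be the product of the primes in $(z^{1-\eta},z]$. Let $f$ be as in (2.1), with mean value $\gamma$. Then there are tiled sets $U_\pm\subset[1,y^{1+19\eta}]$ with*
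$$\pm(\bar f(U_\pm)-\gamma)\ge\delta/2.$$

*Proof.* As $z$ is large, $(q,W)=1$. Take $k=qW$, and let $F(n)=f(n)$ if $(n,W)=1$ and $F(n)=0$ otherwise. Then $\gamma_F=\gamma\phi(W)/W$. For $\xi\le\frac23\log z$, the primes dividing $W$ contribute $O(1)$ to each of $H$, $H_2$ and $J$.

We have $H_0(\pi)=O(1)$ and $H_0(\xi)\ge ce^{(1-\eta)\xi}$. So there is a $\xi\ge\pi$ for which $H=(1+12\eta)u$, and it satisfies
$$
\xi\le\frac{\log(2u/c)}{1-\eta}\le0.51\log z. \tag{3.1}
$$
For this $\xi$ we have $H_2\le\eta^2H+O(1)$. Since $z\ge u^2$, we also have
$$J\ll1+e^{2\xi}z^{-0.99}\ll u^{1/5}.$$
Thus $\tau^2\le5\eta^2+O(u^{-4/5})\le9\eta^2$. Theorem 3.1 now provides $v_\pm$ with
$$
(1+5\eta)u\le v_\pm\le(1+19\eta)u,\qquad \pm E(v_\pm)\ge\frac{e^{H/2}}{20\xi H}e^{-\xi v_\pm}\ge e^{-\xi v_\pm}.
$$
By (3.1), $e^{-\xi v_\pm}\ge\delta$ once $u_0$ is large.

Put $G(t)=\sum_{n\le t}(F(n)-\gamma_F)$ and $\sigma=1-\xi/\log z\ge0.49$. We have shown that $\pm G(z^{v_\pm})\ge z^{\sigma v_\pm}$. For $0\le t\le Wy$, the first part of Theorem 3.1 gives
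$$
|G(t)|\le t^\sigma e^{2H}\le Wy^\sigma e^{3u}\le\tfrac12y^\sigma z^{2\eta u}\le\tfrac12z^{\sigma v_\pm}.
$$

For each sign let $Y_1=[z^{v_\pm}]$, and let $Y_0$ be the least non-negative residue of $Y_1$ modulo $Wy$. Then $Y_0<Wy\le Y_1/2$, so these numbers define a tiled set $U_\pm$. It has $(Y_1-Y_0)\phi(W)/W\le z^{v_\pm}$ elements, and
$$
\pm|U_\pm|(\bar f(U_\pm)-\gamma)=\pm(G(Y_1)-G(Y_0))\ge\tfrac12z^{\sigma v_\pm}\ge\tfrac12\delta z^{v_\pm}.
$$
This proves the Corollary. ∎

## 4. Proof of the general theorems

Take $q$ and $U_\pm$ as in Corollary 3.2, and put $Y=y^{1+19\eta}$. Since $z$ is large,
$$
q\le e^{1.1z},\qquad q/\phi(q)\ll1,\qquad 1/\delta\le Y\le\exp(2\sqrt z\log z). \tag{4.1}
$$

*Proof of Theorem 2.4.* Some block $S$ of $U_+$ and some block $T$ of $U_-$ satisfy $\bar f(S)-\bar f(T)\ge\delta$. By (4.1) we have $CqY/\delta+Y^2\le e^{2z}$. Apply Proposition 2.2. ∎

*Proof of Theorem 2.5.* Apply Proposition 2.3 with $U=U_+$ and $V=U_-$. Its hypotheses follow from (4.1) and the lower bounds on $Q$. Moreover $\theta\le\delta/C+e^{-0.4z}$. For large $C$ and $z$, the term $\theta|\mathcal A|$ is therefore absorbed by the left side. ∎

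For the two deductions take $\eta=\min(\epsilon/30,1/100)$. By (1.2) there is a $c>0$ for which the first condition in (2.6) holds for all large $z$.

*Deduction of Theorem 1.1.* Put $z=\frac12\log x$ and write $y=z^v$. For large $x$ we have $u\le v\le(1+\eta)u$ and $v\le\sqrt z$. Theorem 2.4, with $v$ in place of $u$, gives the required progressions, because
$$\tfrac12v^{-(1+21\eta)v}\ge u^{-(1+\epsilon)u}$$
when $u_0$ is large. ∎

*Deduction of Theorem 1.2.* Put $z=\frac14\log x$ and $y=[(\log x)^{(1+\eta)u}]=z^v$. Then $u\le v\le(1+2\eta)u$ and $v\le\sqrt z$, and
$$\delta=v^{-(1+21\eta)v}\ge u^{-(1+25\eta)u}.$$
Since $u\le\log\log x$, we have $Q\ge x^{3/4}=e^{3z}$ and
$$
\frac{\delta yQ}{x}\ge\frac12\Big(\frac{(\log x)^\eta}{u^2}\Big)^u\to\infty.
$$
So Theorem 2.5 applies with $X=x$. Its implied constant is absorbed by taking $u_0$ large. ∎

## 5. Limitations to the equidistribution of sets of primes

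A set of large primes lies entirely in the reduced classes modulo $q$. We do not know how it is spread among those classes, but averaging over the difference of the progression makes that irrelevant.

*Proof of Theorem 1.3.* Let $a(n)$ be the indicator function of $\mathcal A$. Put $z=\frac14\log x$, and let $q$ be the product of the primes in $(z^{0.99},z]$. Take $y=\lceil z^u\rceil$, where $u\ge A+1$ is a large constant.

Apply Corollary 3.2 with $1$ in place of $W$, and with $f$ the indicator function of the integers coprime to $q$. We obtain a constant $\delta_1>0$ and a set $T=\{t_0,\dots,t_0+y-1\}$ that contains at most $(1-\delta_1)y\phi(q)/q$ integers coprime to $q$.

Let $\mathcal L$ be the set of $\ell\equiv1\pmod W$, coprime to $q$, in $(Q,\,Q+Wq[Q/(Wq)]\,]$. It has $\gg Q$ elements, equally many in each reduced class modulo $q$. For $\ell\in\mathcal L$ put
$$
\Sigma(\ell)=\frac qy\sum_{n\equiv\ell t_0\ (q)}\ \sum_{0\le j<y}a(n+j\ell)=\frac qy\sum_{t\in T}\mathcal A(q;\ell t).
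$$
If $(t,q)>1$ then $\mathcal A(q;\ell t)=0$. Otherwise its mean over $\ell\in\mathcal L$ is exactly $|\mathcal A|/\phi(q)$. Hence
$$
\frac1{|\mathcal L|}\sum_{\ell\in\mathcal L}\Sigma(\ell)\le(1-\delta_1)|\mathcal A|. \tag{5.1}
$$

Call $\ell$ *regular* if $\mathcal A(\ell;b)\ge(1-\delta_1/4)g(\ell;b)|\mathcal A|/\ell$ for all $b$. Since $x=o(y\ell)$, the interval $[n,n+y\ell)$ contains $(x,2x]$ for a run of $(1+o(1))y\ell/q$ values of $n\equiv\ell t_0\pmod q$. For these $n$, the sum over $j$ equals $\mathcal A(\ell;n)$. As $(\ell,q)=1$, Lemma 2.1 shows that $g(\ell;n)$ has mean $1+o(1)$ over the run.

So every regular $\ell\in\mathcal L$ has $\Sigma(\ell)\ge(1-\delta_1/2)|\mathcal A|$. Since $\Sigma(\ell)\ge0$ for all $\ell$, (5.1) shows that at least a proportion $\delta_1/2$ of $\mathcal L$ is not regular. ∎

## 6. Further examples

### 6a. The usual models

Let $F=F_1\cdots F_k$ be a product of distinct irreducible non-constant integer polynomials with positive leading coefficients. Suppose that $F$ has $\nu(p)<p$ roots modulo each prime $p$. The Bateman–Horn prediction for the integers $n$ near $x$ with every $F_i(n)$ prime has $\rho\asymp(\log x)^{-k}$, $W=1$, and
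$$
g(\ell;n)=\prod_{p\mid\ell}\frac p{p-\nu(p)}\,\mathbf 1_{p\nmid F(n)}.
$$
Properties (M1) and (M2) are immediate. Expanding the product gives (M3), with coefficient sum $e^{O(\omega(\ell))}$, where $\omega(\ell)$ counts the prime factors of $\ell$. Also $\beta(p)\ge\nu(p)/\deg F$, so (1.2) follows from the prime ideal theorem. The case $F(n)=n$ is the model for the primes, and $F(n)=n(n+2)$ is the model for the twin primes.

For the first example in §1a, apply Theorem 1.1 to an interval of length $\exp((\log x)^\theta)$, where $\theta\le\epsilon$ is so small that $A/\theta>u_0$. One of the two progressions then has $|\Delta|\gg1$.

For the second, use an interval of length $\sqrt x$ and note that $u\log u\le(\tau+o(1))\log y$. In both cases the predicted density varies negligibly over the interval. The progression we find has no local obstruction, since otherwise its count and its prediction would both be zero.

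The third example is Theorem 1.2 with $u=\max(A,u_0)$.

In [5] one starts from a multiplicative function $0\le h\le1$, and predicts that a proportion $h(d)/d$ of the sequence is divisible by $d$. The prediction $g(\ell;n)$, written $f_\ell(n)/\gamma_\ell$ there, depends only on $(n,\ell)$. It satisfies (M1) and (M2) by construction. It is at most $2^{\omega(\ell)}$, so Möbius inversion gives (M3). Since $g(p;0)=h(p)$, we have $\beta(p)\ge1-h(p)$. Thus (1.2) holds for sums of two squares, for the norms of the ideals in a given class of a number field other than $\mathbb Q$, and for the Wirsing sequences of [5, §6].

### 6b. A sequence that is regular for smaller differences

For the model of the primes, the sequence below is the truncated Ramanujan expansion of the von Mangoldt function used by Heath-Brown [6].

*Proof of Theorem 1.4.* Put
$$
e_d(n)=\sum_{k\mid d}\mu(d/k)g(k;n),\qquad a(n)=\sum_{\substack{d\le D\\(d,W)=1}}e_d(n).
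$$
Let $I$ have first term $b$ and difference $\ell\le D$, with $(\ell,W)=1$. By Lemma 2.1,
$$
\sum_{n\in I}e_d(n)=|I|\sum_{k\mid d}\mu(d/k)\,g((k,\ell);b)+O_\epsilon(d^\epsilon).
$$
If $d\mid\ell$, the sum over $k$ equals $e_d(b)$. Otherwise some prime $p$ divides $d$ to a higher power than it divides $\ell$. The terms $k$ and $k/p$ with $p\nmid d/k$ then cancel in pairs, and the remaining terms have $\mu(d/k)=0$. Summing over $d\le D$ gives
$$
\mathcal A(I)=|I|\sum_{d\mid\ell}e_d(b)+O_\epsilon(D^{1+\epsilon})=g(\ell;b)|I|+O_\epsilon(D^{1+\epsilon}).\qquad∎
$$

With $D=y^{1-\epsilon}$ and $\rho=1$, this sequence has $\Delta(I)\ll y^{-\epsilon/2}$ on every $y$-term progression whose difference is coprime to $W$ and at most $y^{1-\epsilon}$. For real sequences, then, irregularities of Maier's size become unavoidable just when the difference reaches the number of terms, up to a factor $y^{\pm\epsilon}$.
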